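\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\tl}{\widetilde}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
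\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}

\title[The Chow ring of two series of symplectic varieties]{The Chow ring of the symplectic varieties attached to Gushel--Mukai varieties and cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Beauville--Voisin conjecture predicts that the divisors and the Chern classes of an irreducible symplectic variety generate a subring of the Chow ring which injects into cohomology. We prove it for every member of the two infinite series of locally complete families attached to Gushel--Mukai varieties and to cubic fourfolds. Double EPW sextics are the first term of the first series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective irreducible symplectic variety. By Mumford's theorem the cycle map
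\[
CH^*(X)\to H^*(X,\Q)
\]
has a very large kernel; all Chow groups in this paper have rational coefficients. Starting from the case of $K3$ surfaces \cite{BV}, Beauville predicted in \cite{Bea} that this kernel contains no non-zero polynomial in divisor classes. Voisin added the Chern classes in \cite{Voi}.

\begin{conj}[Beauville, Voisin]\label{conj}
The cycle map is injective on the subalgebra of $CH^*(X)$ generated by the divisors and the Chern classes of $X$.
\end{conj}

The conjecture is known for several special families: Hilbert schemes of $K3$ surfaces in a range of dimensions \cite{Voi}, generalized Kummer varieties \cite{Fu}, and double EPW quartics \cite{Maz}. See also \cite{Rie,MN} for divisors alone. For locally complete families the literature contains the following.

\begin{thm*}
Conjecture \ref{conj} holds for
\begin{itemize}
\item Fano varieties of lines on cubic fourfolds (Voisin \cite{Voi});
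\item very general double EPW sextics (Ferretti \cite{Fer}), and in fact all smooth ones (Laterveer \cite{Lat}, after \cite{LV1});
\item very general Debarre--Voisin fourfolds (Akazawa \cite{Aka});
\item very general Lehn--Lehn--Sorger--van Straten eightfolds (Fu, Laterveer and Vial \cite{FLV}; see \cite{LV2} for partial results on the special ones).
\end{itemize}
\end{thm*}

Double EPW sextics begin an infinite series of locally complete families of polarized varieties of $K3^{[n]}$ type. This \emph{Gushel--Mukai series} has a family of varieties of dimension $2(p^2+q^2+1)$ for every pair of coprime integers $p,q$. Fano varieties of lines begin a similar \emph{cubic series}, with dimensions $2(p^2-pq+q^2+1)$. We recall the definitions below. Our main result is the following.

\begin{thm}\label{main}
Conjecture \ref{conj} holds for every variety in the Gushel--Mukai series and for every variety in the cubic series, whatever its dimension and its Picard number.
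\end{thm}

The second terms of the two series are identified in \cite{FGLZ} and \cite{LPZ}.

\begin{cor}
Conjecture \ref{conj} holds for all smooth double EPW cubes and for all Lehn--Lehn--Sorger--van Straten eightfolds.
\end{cor}

We do not prove the conjecture for all varieties of $K3^{[n]}$ type. Our proof is an induction on Mukai vectors, and it needs two independent vectors of square $2$ to start.

\subsection{Kuznetsov components}

Throughout, $Y$ is either a very general cubic fourfold or a very general Gushel--Mukai sixfold, that is, a double cover of $\Gr(2,5)$ branched along a quadric section. In particular the coefficients of its equation are algebraically independent over $\Q$.

The Kuznetsov component $\cC\subset D^b(Y)$ is the orthogonal of an exceptional collection of bundles pulled back from $\P^5$ or $\Gr(2,5)$. Its Serre functor is $[2]$. Its numerical Grothendieck group $N$, with the form $(u,v)=-\chi(u,v)$, is the root lattice $A_2$ for the cubic and $A_1\oplus A_1$ for the sixfold. We put
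\[
n_v=v^2/2+1 .
\]
The next statement collects results of \cite{BLMS}, \cite[Sections 20, 21, 29]{BLMNPS} and \cite[Theorems 1.2--1.7]{PPZ}. Gushel--Mukai fourfolds give the same categories as sixfolds \cite{KP}.

\begin{prop}
The category $\cC$ has a stability condition $(Z,\cP)$, with $Z\colon N_{\mathbb R}\to\C$ an isomorphism, such that the following hold.
\begin{enumerate}[i)]
\item Lying in $\cP(I)$, for an interval $I$, is an open condition in families. For $v\ne0$ the stack $\cM(v)$ of semistable objects of class $v$ and fixed phase is non-empty, of finite type, and has a proper good moduli space $M(v)$.
\item If $v$ is primitive, $M(v)$ is a projective irreducible symplectic variety of $K3^{[n_v]}$ type. The Mukai map is an isometry from the orthogonal of $v$ in the topological $K$-theory of $\cC$ to $H^2(M(v))$.
\item A generator of $v^\perp\cap N$ gives a polarization of $M(v)$. As $Y$ varies, these polarized varieties form a locally complete family.
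\end{enumerate}
\end{prop}

\begin{defin}
The Gushel--Mukai series, respectively the cubic series, consists of all smooth polarized deformations of the varieties $M(v)$, with $v\in N$ primitive and $Y$ a sixfold, respectively a cubic.
\end{defin}

\subsection{Plan of the paper}

Integrating products of Chern characters of the universal object over $M(v)$ gives cycles on the powers of $Y$. By Markman's formula for the diagonal these cycles control the Chow ring of $M(v)$; this idea is used in \cite{MZ,Bul,FLV}. We shall compute all of them modulo rational equivalence. The answer, stated in Section \ref{integrals}, is a Gaussian integral. For sheaves on $K3$ surfaces, the universality of the corresponding cohomological integrals is due to Markman and Oberdieck \cite{Obe}.

In Sections \ref{gaussian} and \ref{wall} we show that the Gaussian integrals and the geometric ones satisfy the same relation whenever three Mukai vectors add up to zero. In Section \ref{fourfolds} we check that they agree for vectors of square $2$, and in Section \ref{induction} we deduce that they always agree.

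This is not yet enough, because the injectivity of the cycle map on all the cycles so obtained is a form of Kimura's finite-dimensionality conjecture. Section \ref{relations} shows that polynomials in divisors and Chern classes avoid this difficulty. Maulik and Negu\c t \cite{MN} avoided it for divisors on Hilbert schemes by a different method. Section \ref{conclusion} finishes the proof by specialization.

\section{Tautological integrals}\label{integrals}

\subsection{The Mukai motive}

For a Chow motive $W$ and a smooth projective variety $S$ we write $CH^k(S,W)=\Hom(\mathbf 1,\h(S)(k)\otimes W)$, and we omit $S$ if it is a point.

Let $\dim Y=2d$, and call \emph{ambient} the classes pulled back from $\P^5$ or $\Gr(2,5)$. They span a Tate summand of $\h(Y)$, whose orthogonal complement we write as $T(-d)$. For the sixfold this is the anti-invariant part under the covering involution. Multiplication by an ambient class of positive codimension is zero on $T(-d)$. For the cubic this holds because the product of $\Delta_Y$ with the hyperplane class is restricted from $\P^5\times\P^5$. For the sixfold it is Xu's theorem \cite{Xu} that the natural Chow--K\"unneth decomposition is multiplicative.

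We give $T$ the intersection form multiplied by $(-1)^{d+1}$, and put
\[
V=(N\otimes\mathbf 1)\oplus T .
\]
This is a motive of dimension $24$ with a non-degenerate symmetric form. Let $\Omega\in CH^0(V^{\otimes2})$ and $\Omega_T\in CH^0(T^{\otimes2})$ be the inverse forms.

A class is \emph{generically defined} if it is invariant under the automorphisms of $\C$ which fix the equation of $Y$. Such a class spreads out over the universal family.

\begin{lemma}\label{franchetta}
A generically defined, homologically trivial class in $CH^j(T^{\otimes m})$ vanishes if $m\le3$, or if $m=4$ and $j=0$. For the cubic it also vanishes if $m=4$ and $j$ is arbitrary.
\end{lemma}

\begin{proof}
For the cubic this is \cite[Theorem 2]{FLV}. For the sixfold we use the same stratification method. The class extends to the $m$-th fibre power of the family $\{y^2=Q(p)\}$, where $Q$ ranges over all quadrics, $p\in\Gr(2,5)$ and $y\in\mathcal O(1)_p$. Stratify $\Gr(2,5)^m$ by the coincidences among the $p_i$, and set apart the locus of four distinct collinear points.

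On the other strata the distinct points impose independent conditions on $Q$. The preimage of such a stratum is an affine bundle over a union of vector bundles, given by $y_i=\pm y_k$ when $p_i=p_k$. It therefore contributes only products of ambient classes, diagonals and graphs of the involution.

The collinear locus has codimension $12$. Its preimage is an affine bundle over a bundle of quadric cones of rank $4$, so it is irreducible. For $j=0$, which means codimension $12$, it contributes only its fundamental class. This is invariant under each involution, so it has no component in $T^{\otimes4}$.

Now project to $T^{\otimes m}$. A diagonal joining an odd number of factors is killed by the involution, and one joining four factors has codimension $18$. Only products of copies of $\Omega_T$ remain, and these are independent in cohomology.
\end{proof}

Let $E$ be a family of objects of $\cC$ over a smooth projective $S$. By semiorthogonality the ambient component of $\ch(E)\sqrt{\mathrm{td}_Y}$ lies in $CH^*(S)\otimes N$. So this class has components $a_k(E)\in CH^k(S,V)$, and Grothendieck--Riemann--Roch gives
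\begin{equation}\label{grr}
\ch_k\bigl(-\RHom(G,E)\bigr)=\sum_{i+j=k}(-1)^i\bigl(a_i(G),a_j(E)\bigr).
\end{equation}
Put $a(t)=\sum a_kt^k$. Twisting $E$ by a line bundle of class $\xi$ multiplies $a(t)$ by $e^{\xi t}$. If the objects have class $v\neq0$, the normalized series
\[
\tl a(t)=e^{-\eta t}a(t),\qquad \eta=(a_1,v)/v^2,
\]
is unchanged by twisting. In particular it is defined on $M(v)$ for primitive $v$, although the universal family may be twisted.

\begin{lemma}\label{generic}
If $\lambda^2=2$, the classes $\int_{M(\lambda)}\tl a_{k_1}\otimes\dots\otimes\tl a_{k_m}$ are generically defined. Moreover, for every family $E$, the component of $a_k(E)$ in $T$ vanishes for $k\le0$.
\end{lemma}

\begin{proof}
Every non-zero semistable object $E$ has $\dim\Ext^1(E,E)=[E]^2+2\dim\Hom(E,E)\ge4$. By Mukai's lemma \cite[Section 2]{BB}, the sum of these dimensions over the Harder--Narasimhan factors of an object is at most the dimension for the object itself. So $M(\lambda)$ parametrizes, up to even shifts, all objects of class $\lambda$ with $\dim\Ext^1=4$. This description does not involve the stability condition, which proves the first claim.

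Let $\tau$ be the component of $\tl a_1$ in $T$, and let $h$ be the polarization. By the Fujiki relation and Lemma \ref{franchetta}, $\int h^2\tau\otimes\tau$ is a non-zero multiple of $\Omega_T$. Hence $T$ is a summand of $\h(M(\lambda))(1)$, and $CH^k(S,T)$ is a summand of $CH^{k+1}(S\times M(\lambda))$. For $k\le0$ the latter is spanned by pull-backs from the two factors. The projector onto $T$ kills these, because $T$ has no Hodge classes.
\end{proof}

\subsection{Polynomials and Gaussian functionals}

Now regard $a_1,a_2,\dots$ as variables with values in $V$, with $\deg a_k=k$, and put $a_0=v$. A \emph{polynomial} is a linear combination of expressions formed from the $a_k$, vectors of $N$ and $\Omega$ by tensor products, permutations and contractions. The contraction of $\Omega$ is $24$. After splitting off $N$ we may assume that a polynomial takes values in some $T^{\otimes m}$, and we then say that it has $m$ \emph{legs}.

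A polynomial is \emph{invariant} if it is unchanged by the translations $a(t)\mapsto e^{\xi t}a(t)$. Equivalently, it is a polynomial in $\tl a$. For a polynomial $f(x)$ in one variable we define $a(f)$ linearly by $a(x^k)=k!\,a_k$.

Let $v$ be primitive, $n=n_v$, and let $\cE$ be the class $-\RHom$ of the two normalized universal objects on $M(v)^2$. Off the diagonal it is a twist of a vector bundle of rank $2n-2$. We have
\begin{equation}\label{diagonal}
\Delta=c_{2n}(\cE),\qquad \ch(T_{M(v)})=2+\ch(\cE)|_\Delta .
\end{equation}
The first formula is Markman's \cite{Mar}; for Chow groups and Kuznetsov components see \cite{MZ} and \cite[Section 1]{FLV}. By \eqref{grr}, each term of $c_{2n}(\cE)$ has at most $n$ contractions in $T$ between the two factors. Letting the diagonal act gives the following.

\begin{lemma}\label{detect}
A class $\alpha\in CH^*(M(v),W)$ vanishes if $\int\alpha\otimes P=0$ for all invariant polynomials $P$ with at most $n$ legs.\qed
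\end{lemma}

The \emph{Gaussian functional} with means $m_k$ and scalar covariances $C_{kl}$ is defined on polynomials by Wick's rule. One sums over all ways of replacing some factors $a_k$ by $m_k$ and pairing off the others, a pair $a_k\otimes a_l$ being replaced by $C_{kl}\Omega$. The resulting coefficients are polynomials in $\dim V$. So the usual rules of Gaussian integration, valid for quadratic spaces of every large dimension, remain valid for $V$.

\begin{defin}
Let $q$ be a variable and write $f(z-q/z)=\sum f_kz^k$. We let $\E_v$ be the Gaussian functional for which $a(f)$ has mean $f_0v$, and $a(f),a(g)$ have covariance $-\sum_{k>0}kf_kg_{-k}$. We let $\Gamma_v(P)$ be the coefficient of $q^{n_v}$ in $\E_v(P)$.
\end{defin}

Thus $\Gamma_v(P)$ is an explicit combination of products of copies of $\Omega_T$, and it is zero on homogeneous $P$ of degree other than $2n_v$. The next four sections prove the following formula.

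\begin{thm}\label{formula}
For every primitive $v\in N$ and every invariant polynomial $P$ with $m$ legs,
\[
\int_{M(v)}P=\Gamma_v(P)\qquad\text{in }CH^*(T^{\otimes m}).
\]
\end{thm}

\section{Gaussian computations}\label{gaussian}

Let $v_1+v_2+v_3=0$ and put $n_i=n_{v_i}$. Take three series of variables $a^i$ with $a^i_0=v_i$ and $a^1+a^2+a^3=0$. Let $P$ be a polynomial in them which is invariant under simultaneous translation. For $i\ne j$ put
\[
c^{ij}_\xi=\sum_{k\ge0}\xi^{-(v_i,v_j)-k}c_k ,
\]
where the $c_k$ are the Chern classes attached to the Chern character $-\sum_{k,l}(-1)^k(a^j_k,a^i_l)$. Write $P$ in terms of $a^i$ and $a^j$. For functionals $\psi,\psi'$ on invariant polynomials we set
\[
I_{ij}(\psi,\psi';P)=(\psi\otimes\psi')\Res_\xi\,P(e^{\xi t}a^i,a^j)\,c^{ij}_\xi ,
\]
where $\Res_\xi$ is the coefficient of $\xi^{-1}$. This makes sense because the residue is invariant in $a^i$ and $a^j$ separately.

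Let $x$ be a rational function on $\P^1$ with three simple poles $y_i$. Let $J$ be a Gaussian one-form with covariance $-dy\,dy'/(y-y')^2$, whose mean $\bar J$ has simple poles at the $y_i$ with residues $v_i$. The formula $a^i(f)=\Res_{y_i}f(x)J$ defines a Gaussian functional $\E_x$, which does not depend on the coordinate $y$. The same construction with the two poles of $z-q/z$ gives $\E_v$.

\begin{prop}\label{triality}
Let $x=\rho_3y-\rho_1/(y-1)-\rho_2/y$, with $(y_1,y_2,y_3)=(1,0,\infty)$. Then $I_{12}(\Gamma_{v_1},\Gamma_{v_2};P)$ is the coefficient of $\rho_1^{n_1}\rho_2^{n_2}\rho_3^{n_3}$ in $\E_x(P)$. Consequently
\[
I_{12}(\Gamma_{v_1},\Gamma_{v_2};P)=\pm I_{32}(\Gamma_{v_3},\Gamma_{v_2};P),
\]
with a sign independent of $P$.
\end{prop}

The determinant in the proof is a power of the tau function of Kokotov and Korotkin \cite{KK}. Its cancellation against a Jacobian when $\dim V=24$ is familiar from Mandelstam's light-cone treatment of the bosonic string.

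\begin{proof}
The M\"obius maps permuting the poles permute the $\rho_i$ up to sign, and change $x$ by a constant. So the first assertion implies the second.

Translate $\E_{v_i}$ by $\xi_i$, so that it is attached to $\xi_i+z-q_i/z$, and put $\xi=\xi_1-\xi_2$. Call \emph{cut $i$} the segment joining the two critical values of this function. In the translated variables
\[
c^{12}_\xi=\exp\bigl(-(a^1,a^2)(\log(x_1-x_2))\bigr).
\]
We work with power series in the $q_i/\xi^2$, and think of these as small. Contour integrals include the factor $1/2\pi i$. Choose
\[
x(z)=z-\frac{\alpha_1}{z-z_1}-\frac{\alpha_2}{z-z_2},\qquad\zeta=z_1-z_2,
\]
so that its critical values are the ends of the two cuts. Then $q_i/\alpha_i$ and $\xi/\zeta$ are power series in $\alpha_1/\zeta^2,\alpha_2/\zeta^2$ with constant term $1$. Off the cuts $x$ has inverse branches $s_1,s_2,s_3$, which tend to $z_1,z_2,\infty$ at infinity. Cut $i$ exchanges $s_i$ and $s_3$.

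\emph{Step 1.} We claim that
\begin{equation}\label{coupled}
(\E_{v_1}\otimes\E_{v_2})(P\,c^{12}_\xi)=\Phi\cdot\E_x(P)
\end{equation}
for a scalar series $\Phi$. Both sides are Gaussian up to a factor. So it suffices to compare their means after weighting by $\exp(a^1(p_1)+a^2(p_2))$, for vector-valued polynomials $p_i$.

For a single $\E_v$ weighted by $\exp a(p)$, the mean is $f\mapsto\oint f(x)\theta$, where $\theta=v\,dz/z-d\sum_{k>0}p_kz^k$. The form $\theta$ lives on the sheet containing $z=0$, extended slightly across the cut. It has only a simple pole at $z=0$, of residue $v$, and its two values over a point near the cut add up to $-dp$. These properties determine $\theta$, since the difference of two solutions extends to a holomorphic form on $\P^1$.

The means $m_1,m_2$ on the left of \eqref{coupled} are determined, order by order, by the following condition: $m_1$ is the mean of $\E_{v_1}$ for the weight $p=p_1-m_2(\log(x-\cdot))$, and symmetrically for $m_2$.

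On the right, the weighted mean $\theta$ of $J$ is $\bar J$ plus the differentials of the principal parts of $p_i(x)$ at $z_i$, for $i=1,2$. Thus $\theta_i=\theta-dp_i(x)$ has a simple pole at $z_i$ and represents the mean $m_i$. The trace $\sum s_i^*\theta$ has no finite poles, so it equals $dp_1+dp_2$. The residue theorem gives $s_2^*\theta_2=-m_2(dx/(x-\cdot))$. Hence
\[
s_1^*\theta_1+s_3^*\theta_1=-dp_1-s_2^*\theta_2=-d\bigl(p_1-m_2(\log(x-\cdot))\bigr).
\]
This is the required condition, and \eqref{coupled} follows.

\emph{Step 2.} We compute $\Phi$. Put
\[
\beta(z,z')=\bigl(\bar J(z),\bar J(z')\bigr)-24\,\frac{dz\,dz'}{(z-z')^2},
\qquad\beta_{ik}=\frac{\beta(s_i(x),s_k(x))}{dx}.
\]
Differentiating $c^{12}_\xi$ and using \eqref{coupled} gives $\partial_{\xi_1}\log\Phi=-\oint\beta_{12}$, where the contour surrounds cut $1$.

The trace of $\beta(s_1(x),\cdot)$ is $-24\,dx\,dx'/(x-x')^2$. So $\beta_{12}+\beta_{13}$ can be expressed through $s_1$ alone. It is holomorphic off cut $1$ and is $O(dx/x^2)$ at infinity. Therefore $\partial_{\xi_1}\log\Phi=\oint\beta_{13}$, which is the sum of the residues of $\beta_{13}$ at the two ends of the cut.

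Let $b=x(e)$ be a critical value. Write $\bar J=j\,dz$, and put $\kappa=1/x''(e)$, $A=\kappa x'''(e)$, $B=\kappa x''''(e)$. The local involution sends $e+s$ to $e-s-As^2/3-A^2s^3/9+\cdots$, and substitution gives
\begin{equation}\label{residue}
\Res_b\beta_{13}=-\tfrac12\kappa\bigl(j(e)^2+B-A^2\bigr).
\end{equation}

If we vary $b$ and fix the other critical values, then $\partial_bx=\kappa x'(z)/(z-e)$. For another critical point $e'$ this gives
\begin{align*}
\partial_bz_i&=\frac{\kappa}{e-z_i},&\partial_b\log x''(e')&=\frac{-2\kappa}{(e-e')^2},\\
\partial_b\log\alpha_i&=\frac{\kappa}{(e-z_i)^2},&\partial_b\log x''(e)&=\kappa\Bigl(\frac B3-\frac{A^2}2\Bigr).
\end{align*}
Differentiating $\log(x'/(z-e))$ twice at $e$ shows that
\[
\frac B3-\frac{A^2}4=\sum_i\frac2{(e-z_i)^2}-\sum_{e'\ne e}\frac1{(e-e')^2}.
\]
Let $\Pi$ be the product of the values of $x''$ at the four critical points. The formulas above say that \eqref{residue} is the logarithmic derivative with respect to $b$ of
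\[
\alpha_1^{-n_1-1}\alpha_2^{-n_2-1}\zeta^{-(v_1,v_2)}\Pi^{-1/2}.
\]
So $\Phi$ equals this expression, up to a function of $q_1,q_2$.

\emph{Step 3.} The Jacobian of the critical values with respect to $(z_1,z_2,\alpha_1,\alpha_2)$ is a confluent Cauchy determinant. Up to sign it is the Vandermonde determinant of the critical points divided by $\alpha_1\alpha_2\zeta^4$, and its square is $\Pi$. The Jacobian with respect to $(\xi_1,\xi_2,q_1,q_2)$ depends only on the $q_i$. Hence
\[
\Phi\,d\xi\,\frac{dq_1\,dq_2}{q_1^{n_1+1}q_2^{n_2+1}}
=\zeta^{-(v_1,v_2)}\,d\zeta\,\frac{d\alpha_1\,d\alpha_2}{\alpha_1^{n_1+1}\alpha_2^{n_2+1}}
\]
up to a function of $q_1,q_2$. Letting $\xi\to\infty$ shows that this function is $1$.

Multiply by $\E_x(P)$ and take residues. Finally substitute $z=z_2+\zeta y$ and $(\rho_1,\rho_2,\rho_3)=(\alpha_1/\zeta,\alpha_2/\zeta,\zeta)$. Since $n_3=n_1+n_2+(v_1,v_2)-1$, we obtain the stated coefficient.
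\end{proof}

\begin{lemma}\label{dominant}
Assume that $v_2,v_3$ are linearly independent and $(v_2,v_3)\le1$. There is a polynomial $Q$ without legs, invariant under simultaneous translation, such that
\[
I_{12}(\psi,\Gamma_{v_2};P(a^1)Q)=\psi(P)
\]
for all $\psi$ and all invariant $P$.
\end{lemma}

\begin{proof}
Let $Q$ have degree $k=1-(v_2,v_3)=n_2+n_3-n_1$. Then $\Gamma_{v_2}\Res_\xi Qc^{12}_\xi$ has degree $0$ in $a^1$, so it is a number $C(Q)$, and we need $C(Q)\ne0$. To find such a $Q$ we may replace $V$ by its complex cohomology and allow any polynomial function invariant under translation. Indeed averaging over the orthogonal group of $T$ produces a polynomial without legs with the same $C(Q)$.

Choose $\gamma_1,\gamma_2$ spanning a totally isotropic plane, with $(\gamma_i,v_l)=\delta_{il}$ for $i,l\le2$. Choose a non-isotropic $\gamma$ orthogonal to them and to $N$. The invariant linear forms
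\[
Q_1=(\gamma_1,a^2_1),\qquad Q_2=(\gamma_1,a^1_1+a^2_1)-(\gamma_2,a^2_1)
\]
have means $\rho_2$ and $\rho_3-\rho_1$ under $\E_x$, and zero covariances. The variance of $a^1_1$ is $\rho_1(\rho_2+\rho_3)$. Take $P=(\gamma,a^1_1)^{2n_1}$ and $Q=Q_1^iQ_2^l$, with $i+l=k$, $i\le n_2$ and $l\le n_3$. By Proposition \ref{triality}, $C(Q)\Gamma_{v_1}(P)$ is a non-zero multiple of $\binom{n_1}{n_2-i}\ne0$.
\end{proof}

\section{The wall-crossing argument}\label{wall}

The geometric counterpart of Proposition \ref{triality} is the following.

\begin{prop}\label{crossing}
For every non-zero $v\in N$ there is a functional $\phi_v$ on invariant polynomials, with values in the groups $CH^*(T^{\otimes m})$, such that:
\begin{enumerate}[i)]
\item $\phi_{-v}(P(a))=\phi_v(P(-a))$, and $\phi_v=\int_{M(v)}$ for primitive $v$;
\item if $v_1,v_2,v_3$ span $N_\Q$ and add up to zero, and $v_2$ is primitive, then
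\[
I_{12}(\phi_{v_1},\phi_{v_2};P)=\pm I_{32}(\phi_{v_3},\phi_{v_2};P),
\]
with a sign independent of $P$.
\end{enumerate}
\end{prop}

We use Thaddeus' master spaces \cite{Tha} and Mochizuki's flags \cite{Moc}. The intermediate walls do not contribute because they carry a second cosection, as in Joyce's theory for surfaces with $p_g>0$ \cite{Joy}.

\subsection{Stacks of pairs}

\begin{lemma}\label{long}
If $v_0\in N$ is primitive and $k\ge4$, there is a stable object of class $kv_0$.
\end{lemma}

\begin{proof}
By deformation theory $\cM(kv_0)$ has dimension at least $k^2v_0^2$ everywhere. Objects with $l\ge2$ Jordan--H\"older factors, of classes $k_iv_0$, form a locus of dimension at most
\[
\sum_i(k_i^2v_0^2+1)+\sum_{i<j}(k_ik_jv_0^2+1).
\]
This is smaller than $k^2v_0^2$, because $v_0^2\ge2$ and $\sum_{i<j}k_ik_j>l$.
\end{proof}

Put $u=v_2$, $v=v_3$ and $w=u+v$. Acting by $\tl{GL}{}_2^+(\mathbb R)$, we arrange that $Z$ is rational and that $u$ has phase $1$. The heart $\mathcal A=\cP(0,1]$ is then noetherian. The statement is symmetric in $v_1$ and $v_3$, so we may assume $\operatorname{Im}Z(v)>0$. The phases of $v$ and $w$ then satisfy $0<\theta_v<\theta_w<1$.

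Choose a smooth projective generically finite cover $B\to M(u)$ with a universal family $G$. We consider triangles
\[
K\to E\xrightarrow{\,f\,}G_b,\qquad b\in B,\quad E\in\mathcal A,\quad[E]=w .
\]
As $G_b$ is simple in $\mathcal A$, the map $f$ is zero or surjective. Let $\fX_\theta$ be the stack of triangles with $E\in\cP(\ge\theta)$ and $K\in\cP(\le\theta)$. Let $\fX_\theta^+$ and $\fX^-_\theta$ be the open substacks where $E\in\cP(>\theta)$ and $K\in\cP(<\theta)$ respectively.

For $\theta\in[\theta_v,\theta_w]$ the Harder--Narasimhan factors of $E$ and $K$ have finitely many possible classes. So these stacks are of finite type, and they change only at finitely many \emph{walls} $\theta$. For consecutive walls $\theta<\theta'$ we have
\begin{equation}\label{chambers}
\fX_\theta^+=\fX_{\theta'}^-,\qquad\text{while}\qquad\fX^-_{\theta_v}=\fX^+_{\theta_w}=\emptyset .
\end{equation}

\begin{lemma}\label{git}
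At a wall, $\fX_\theta$ has a proper good moduli space. It carries a vector bundle $\cW$ on which all stabilizers act faithfully, such that $\fX_\theta^\pm$ are the semistable loci of $\det\cW$ and its inverse, relative to the good moduli space.
\end{lemma}

\begin{proof}
We use the existence criterion of \cite[Theorem A]{AHH}: a stack of finite type over $\C$ with affine diagonal has a separated good moduli space if it is $\Theta$-reductive and $S$-complete. The stack of objects of $\mathcal A$ has these two properties (\cite[Section 7]{AHH}; compare \cite[Theorem 21.24]{BLMNPS}). The stack of all pairs $(E,f)$ is affine over its product with $B$, so it has them too.

A filtration of a pair is a decreasing filtration of $E$ with $f(E_{\ge1})=0$. Give it the weight $\sum_i i\operatorname{Im}(e^{-\sqrt{-1}\pi\theta}Z(\mathrm{gr}_iE))$, which is proportional to the weight of a determinant line bundle. The semistable locus is $\fX_\theta$, and an open semistable locus inherits the two properties \cite[Section 6]{AHH}. So $\fX_\theta$ has a separated good moduli space.

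By Lemma \ref{long}, choose a stable $F$ of phase $\theta$ with larger mass than every Harder--Narasimhan factor of that phase which occurs. Then $\Hom(F,K)=0$ and $\Hom(E,F)=0$. The complexes $\RHom(F,E)$ and $\RHom(F,G)$ have amplitude $[0,1]$. Represent the second by vector bundles $U^0\to U^1$ on $B$. The map $\RHom(F,E)\to U^0$ is injective on $H^0$ at every point, so its cone is a vector bundle $\cW$.

A summand $S\in\cP(\theta)$ of $E$ killed by $f$ contributes to $\cW$ the summand $\Ext^1(F,S)$, of rank $([F],[S])>0$. A non-trivial automorphism of a pair is $1+g$, where $g\colon E\to\ker f$ has image $S\in\cP(\theta)$. The map induced by $g$ is a surjection $\cW\to\Ext^1(F,S)$ followed by an injection into $\cW$. So stabilizers act faithfully.

For a filtration whose limit lies in $\fX_\theta$, the pieces $\mathrm{gr}_iE$ with $i\ne0$ lie in $\cP(\theta)$, and $\det\cW$ has weight $\sum i\,([F],[\mathrm{gr}_iE])$. Positive $i$ can occur exactly when $K$ has a subobject in $\cP(\theta)$, and negative $i$ exactly when $E$ has a quotient in $\cP(\theta)$. The Hilbert--Mumford criterion now identifies the two semistable loci. They have trivial stabilizers, so they are algebraic spaces, projective over the good moduli space.

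We prove properness by induction on $\operatorname{Im}Z(w)$ and descending induction on $\theta$. Splitting off the Harder--Narasimhan factor of $E$ of phase $\theta$ degenerates any pair to the sum of a semistable object and a pair in $\fX^+_\theta$ for some class $w'$. If $\operatorname{Im}Z(w')=0$, the latter space is $B$. Otherwise it is $\fX^-_{\theta'}$ for the class $w'$ and a wall $\theta'>\theta$, and is proper by induction. Thus the separated good moduli space is covered by the images of finitely many universally closed stacks.
\end{proof}

At the two extreme walls we make a simpler choice, for which the same proof works. We take $\cW=\Ext^1(F,E)$ at $\theta_w$, and $\cW=\Ext^1(F,K)$ at $\theta_v$.

\subsection{Reduced classes and flags}

By \cite[Section 5]{BD}, the Serre trace $\Ext^2(E,E)\to\C$ underlies a closed one-form of degree $-1$ on the derived stack of objects of $\cC$. Such a form is exact, since the obstruction lies in the kernel of the injection $H^0_{dR}\to H^0(\mathcal O)$. Write it as $d\epsilon$, with $\epsilon$ a function of degree $-1$. Passing to the derived zero locus of $\epsilon$ keeps the underlying stack and removes the trace from the obstructions. All our virtual classes refer to this reduced structure.

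The derived stack of pairs has tangent complex $\RHom(E,K)[1]$ over $B$. On $\fX_\theta$ this has amplitude $[-1,1]$, and the obstruction space is $\Hom(K,E)^\vee$. The trace on $E$ is evaluation at the given map $K\to E$. That map is non-zero, because $G_b$ is indecomposable and $K,E\ne0$. Hence the reduced structure on $\fX_\theta$ is quasi-smooth.

Let $r$ be the rank of $\cW$, and let $\fF\to\fX_\theta$ be its bundle of full flags, with relative tangent bundle $T_{fl}$. Choose relatively ample rational weights $\chi_1,\dots,\chi_r$ for the graded pieces, with sum zero, such that distinct non-empty subsets have distinct averages. Let $\fF^t$ be the relative semistable locus for the weights $\chi_j+t$. For $|t|$ large it is the flag bundle over $\fX^+_\theta$ or $\fX^-_\theta$, according to the sign of $t$.

A torus fixing a point of $\fF^t$ gives a decomposition $E=E_0\oplus\bigoplus S_i$ with $f(S_i)=0$, compatible with the flag. Each $S_i$ determines a non-empty set of steps of the flag. By semistability the weights $\chi_j+t$ add up to zero on this set. So there is at most one $S_i$, and there is none except for finitely many $t$. Stabilizers lie in a Borel subgroup, so those of closed points have identity component trivial or $\Gm$.

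We define $\phi_v$, for any $v\ne0$, by the same construction on $\cM(v)$ with $\cW=\Ext^1(F,\cdot)$ and $t=0$. The only tori in the stabilizers are then the scalars. So the complement of the zero section of $\det\cW$ over the semistable flags is a proper Deligne--Mumford stack $M^\sharp(v)$. Put
\[
\phi_v(P)=\frac r{r!}\int_{[M^\sharp(v)]^{vir}}P\,e(T_{fl}).
\]
The virtual class is a rational combination of images of smooth projective varieties, so Section \ref{integrals} applies to it. We fix $F$ and $\chi$ once for each pair $\pm v$, and use the same choices at the extreme walls. For primitive $v$, the stack $M^\sharp(v)$ is a $\mu_r$-gerbe over a flag bundle on $M(v)$, with no obstructions. This gives part i) of the proposition.

\subsection{Crossing the walls}

\begin{proof}[Proof of Proposition \ref{crossing} ii)]
Evaluate $P$ at $(a^1,a^2,a^3)=(-a(E),a(G),a(K))$. Let $t$ be one of the exceptional values for a wall $\theta$. The master space is the semistable locus in $\P(\mathcal O\oplus\det\cW)$ over $\fF$, for the linearization which restricts to $t\pm\delta$ on the two sections, with $\delta$ small. It is a proper quasi-smooth Deligne--Mumford stack with a $\Gm$-action. Its fixed loci are $\fF^{t+\delta}$, $\fF^{t-\delta}$, and the locus where
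\[
E=E_0\oplus S,\qquad K=K_0\oplus S
\]
compatibly with the flag.

We apply the virtual localization formula, which holds in Chow groups without global resolution hypotheses \cite{AKLPR}. We use it on the product of the master space with a power of $Y$, for the class $P\,e(T_{fl})$, and take the residue in the equivariant parameter. It says that the integrals over $\fF^{t+\delta}$ and $\fF^{t-\delta}$ differ by the residue of the integral of $P\,e(T_{fl})/e(N^{vir})$ over the last locus.

Suppose that $E_0$ and $K_0$ are both non-zero. Then $K_0\to E_0$ is non-zero, again because $G_b$ is indecomposable. So the given map $K\to E$ and the composite $K\to S\to E$ are linearly independent invariant elements of $\Hom(K,E)$. Evaluation at the second is a surjective cosection of the reduced obstruction sheaf of the fixed locus. Its virtual class therefore vanishes \cite{KL}.

Two terms remain, both with $t=0$.
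\begin{itemize}
\item If $E_0=0$, then $\theta=\theta_w$. The fixed locus is $B\times M^\sharp(w)$, with virtual normal bundle $\RHom(E,G)$.
\item If $K_0=0$, then $\theta=\theta_v$. The fixed locus is $B\times M^\sharp(v)$, with virtual normal bundle $\RHom(G,K)[1]$.
\end{itemize}
In each case $S$ has weight $\pm1/r$. By Serre duality and \eqref{grr}, the two contributions are $\pm r!\deg(B/M(u))$ times $I_{12}$ and $I_{32}$ respectively.

The integral of $e(T_{fl})$ along a flag bundle is $r!$. So we divide by $r!$ at each wall and add up, using \eqref{chambers}. This gives the relation.
\end{proof}

\section{The fourfolds}\label{fourfolds}

\begin{prop}\label{roots}
Theorem \ref{formula} holds for every $\lambda\in N$ with $\lambda^2=2$.
\end{prop}

Put $X=M(\lambda)$ and write $\tl a_k=b_k\lambda/2+\tl a_k^\perp$, with $\tl a_k^\perp$ orthogonal to $\lambda$. Thus $b_1=0$.

\begin{lemma}\label{cohomology}
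The formula of Theorem \ref{formula} for $\lambda$ holds in cohomology.
\end{lemma}

\begin{proof}
We have $c_1(\cE)=0$, and the classes $c_k(\cE)$ with $k\ge3$ are supported on the diagonal. So $c_3(\cE)=0$. The class $c_5(\cE)$ is symmetric in the two factors, and antisymmetric by Serre duality, so it vanishes too. Thus $\ch_3(\cE)=\ch_5(\cE)=0$. The K\"unneth components of these equations give $\tl a_2^\perp=0$, $\tl a_4^\perp=0$ and $b_3=0$.

On a fourfold of $K3^{[2]}$ type the dual of the Beauville--Bogomolov form is $\frac56c_2(X)$. Moreover $\int c_2(X)^2=828$ and $\int c_2(X)\gamma\gamma'=30(\gamma,\gamma')$; see \cite{Fer}. By \eqref{diagonal} we have $-c_2(X)=2b_2-\frac56c_2(X)$, so $b_2=-c_2(X)/12$. Now take the K\"unneth components of type $(8,0)$ and $(6,2)$ in $\Delta=\ch_2(\cE)^2/2-6\ch_4(\cE)$. With $\Omega'$ the inverse form of $\lambda^\perp$, we obtain
\begin{equation}\label{numbers}
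\begin{aligned}
\int b_2\,\tl a_1\otimes\tl a_1&=-\tfrac52\Omega',&\int b_2^2&=\tfrac{23}4,\\
\int\tl a_3^\perp\otimes\tl a_1&=-\tfrac14\Omega',&\int b_4&=\tfrac5{16}.
\end{aligned}
\end{equation}
The remaining integral, that of $\tl a_1^{\otimes4}$, is given by the Fujiki relation.

For $\E_\lambda$, the non-zero means and covariances of degree at most $4$ are
\[
m_2=-q\lambda,\quad m_4=q^2\lambda/4,\quad C_{11}=q,\quad C_{22}=C_{13}=-q^2/2 .
\]
The variance of $\eta$ is $q/2$, and
\begin{align*}
b_2&=(a_2,\lambda)-\eta^2,& b_4&=(a_4-\eta a_3+\tfrac12\eta^2a_2,\lambda)-\tfrac14\eta^4,\\
\tl a_2^\perp&=a_2^\perp-\eta a_1^\perp,&\tl a_3^\perp&=a_3^\perp-\eta a_2^\perp+\tfrac12\eta^2a_1^\perp .
\end{align*}
Wick's rule gives the four values in \eqref{numbers}, the Fujiki relation, and $\Gamma_\lambda(\tl a_2^\perp\otimes\tl a_2^\perp)=0$. The other monomials of degree $4$ are odd in $a^\perp$, and vanish on both sides.
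\end{proof}

\begin{proof}[Proof of Proposition \ref{roots}]
After removing constant factors $\Omega_T$, a monomial of degree $k$ has at most $k$ legs. So Lemmas \ref{franchetta}, \ref{generic} and \ref{cohomology} prove the formula in degree at most $4$, and in every degree for at most $3$ legs. It remains to show that monomials of degree at least $5$ with at least $4$ legs have integral zero.

By Lemma \ref{detect}, a homologically trivial polynomial with at most one leg vanishes in the Chow group. Let $h$ and $\tau$ be as in the proof of Lemma \ref{generic}. It follows that every $\tl a_k$ is a polynomial in $h,b_2,\tau$, and that
\[
(\tau,\tau)\in\Q b_2+\Q h^2,\qquad b_2\tau\in\Q h^2\tau,\qquad h^3\tau=0 .
\]
We claim also that
\begin{equation}\label{twolegs}
h\,\tau\otimes\tau\in\Q h^3\Omega_T .
\end{equation}
This holds in cohomology. For the cubic it then follows from Lemmas \ref{detect} and \ref{franchetta}.

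For the sixfold, $X$ is a double EPW sextic \cite[Proposition 5.17]{PPZ}. The involution of $Y$ induces an involution $\iota$ of $X$ with $\iota^*\tau=-\tau$. Since automorphisms act faithfully on $H^2(X)$, it is the covering involution. Let $g\colon X\to\P^5$ be the map onto the sextic $X/\iota$. The self-intersection formula gives $g^*g_*=6h(1+\iota^*)$. Hence
\[
12h\,\tau\otimes\tau=\sum_ih^i\int h^{5-i}\tau\otimes\tau .
\]
Only $i=3$ contributes, by the case of two legs. This proves \eqref{twolegs}.

Consequently $h\tau^{\otimes3}=b_2\tau^{\otimes3}=0$, and only the monomials $\tau^{\otimes k}$ with $k\ge5$ are left. It suffices to show that $\mu=\int\tau^{\otimes5}$ vanishes. Indeed, applying the diagonal to $\tau^{\otimes3}$ then expresses it through $\Omega_T\otimes h^2\tau$, and this gives $\tau^{\otimes5}=0$.

For the sixfold $\mu=0$ because $\iota^*\tau=-\tau$. For the cubic choose roots with $\lambda_1+\lambda_2+\lambda_3=0$, and index by $i$ the classes on $M(\lambda_i)$. We apply Proposition \ref{crossing} to $P=h_2^2\tau_1^{\otimes5}$, scaling $h_2$ to have square $1$. For $i=1,3$ the residue selects the class
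\[
c_2=\tfrac12(\tl a^2_1,\lambda_i)^2-\tfrac12(\tl a^2_2,\lambda_2)-(\tau_2,\tau_i)+\cdots,
\]
where the omitted terms are divisible by $h$ or $b_2$ on $M(\lambda_i)$. The first two terms, multiplied by $h_2^2$, integrate over $M(\lambda_2)$ to $\frac94+\frac54=\frac72$. So $I_{12}=\frac72\mu_1$. Substituting $\tau_1=-\tau_2-\tau_3$ gives $I_{32}=-(\frac72-5)\mu_3$, all other terms being zero by the relations above. Thus $7\mu_1=\pm3\mu_3$. Symmetrically $7\mu_3=\pm3\mu_1$, so $\mu_1=0$.
\end{proof}

\section{The induction}\label{induction}

Call a non-zero $v\in N$ \emph{good} if $\phi_v$ is a rational multiple of $\Gamma_v$. For primitive $v$ the multiple is then $1$, by the Fujiki relation. Roots are good by Proposition \ref{roots}.

\begin{lemma}\label{sum}
Let $u,v$ be good and linearly independent, with $u$ primitive and $(u,v)\le1$. Then $u+v$ is good.
\end{lemma}

\begin{proof}
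Put $(v_1,v_2,v_3)=(-u-v,u,v)$ and $\phi_v=c\,\Gamma_v$. Take $Q$ as in Lemma \ref{dominant}. Propositions \ref{crossing} and \ref{triality} give
\begin{align*}
\phi_{v_1}(P)&=I_{12}(\phi_{v_1},\Gamma_u;PQ)=\pm c\,I_{32}(\Gamma_v,\Gamma_u;PQ)\\
&=\pm c\,I_{12}(\Gamma_{v_1},\Gamma_u;PQ)=\pm c\,\Gamma_{v_1}(P).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
We show that every non-zero vector is reached from the roots by Lemma \ref{sum}. The set of vectors reached is stable under $O(N)$. Use coordinates $[p,q]$ in a basis of two roots, with product $0$ for $A_1\oplus A_1$ and $-1$ for $A_2$. Every vector is equivalent to one with $p\ge q\ge0$. In each sum below the first term is primitive, and the product of the two terms is at most $1$.

In both lattices $[p,1]=[0,1]+[p,0]$. For $p,q\ge2$ we use
\[
[p,q]=[p,-1]+[0,q+1]\ \text{ in }A_1\oplus A_1,\qquad
[p,q]=[p,1]+[0,q-1]\ \text{ in }A_2 .
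\]
So it is enough to reach the vectors $[k,0]$, which we do by induction on $k$.

In $A_1\oplus A_1$ we take successively
\[
[2,0]=[1,1]+[1,-1],\quad[3,1]=[2,-1]+[1,2],\quad[3,0]=[0,-1]+[3,1].
\]
For $k\ge4$ we take $[k,0]=[1,k-2]+[k-1,2-k]$. Both terms are reached from the $[j,0]$ with $j<k$.

In $A_2$ the vector $[1,1]$ is a root, and the vectors of each square up to $32$ form at most one orbit. We take successively
\begin{align*}
[2,1]&=[1,0]+[1,1],&[2,0]&=[0,-1]+[2,1],\\
[3,1]&=[1,-1]+[2,2],&[3,0]&=[0,-1]+[3,1],\\
[4,1]&=[1,-2]+[3,3],&[4,0]&=[4,3]+[0,-3].
\end{align*}
For $k\ge5$ we take $[k,0]=[k-1,k-2]+[1,2-k]$. Both terms are equivalent to $[k-1,1]$, and their product is $-k^2+6k-6<0$.
\end{proof}

\section{Relations in cohomology}\label{relations}

In this section $V$ is any Chow motive with a non-degenerate symmetric form whose cohomology is a quadratic space $H$ of dimension $24$. We let $N\subset CH^0(V)$ be a non-degenerate subspace of dimension at most $22$, containing $v$. Polynomials and $\Gamma_v$ are defined as before.

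\begin{prop}\label{lifting}
Let $R$ be a polynomial in the expressions
\[
(\delta,a_1)\quad(\delta\in N\cap v^\perp),\qquad K_k=\sum_{i+j=k}(-1)^i(a_i,a_j)\quad(k\ge2\text{ even}).
\]
If $\Gamma_v(RP)$ is homologically trivial for all invariant $P$, then it is zero for all invariant $P$.
\end{prop}

Let $D\in N\cap v^\perp$ and $s_2,s_4,\dots$ be formal variables. Gaussian integration gives
\[
\E_v\Bigl(P\exp\bigl((D,a_1)+\tfrac12\textstyle\sum s_kK_k\bigr)\Bigr)=\Xi\cdot\E'(P),
\]
where $\Xi$ is a scalar series and $\E'$ is Gaussian. Let $C(t,t')$ be the covariance of $a(t)$ and $a(t')$ for $\E'$, and let $g(t)$ be its coefficient of $t'$. The mean of $a(t)$ has the form $vf(t)+Dg(t)$. The series $f,g,C$ do not depend on $D$.

\begin{lemma}\label{ranktwo}
We have $(t+t')\,C(t,t')=tt'\bigl(f(t)g(t')+g(t)f(t')\bigr)$.
\end{lemma}

\begin{proof}
Let $\Theta=(1/t+1/t')C-f(t)g(t')-g(t)f(t')$. First take $s=0$, and write $e^{t(z-q/z)}=\sum e_k(t)z^k$. Then $f=e_0$, $g=qe_1=-e_{-1}$, and $ke_k=t(e_{k-1}+qe_{k+1})$. Substitute the last relation into $C=-\sum_{k>0}ke_k(t)e_{-k}(t')$. The sum for $(1/t+1/t')C$ telescopes, and gives $\Theta=0$.

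In general let $\kappa(\alpha,\beta)=\sum_ks_k\sum_{i+j=k}(-1)^i\alpha_i\beta_j$, a symmetric form on power series. It satisfies $\kappa(t\alpha,\beta)=-\kappa(\alpha,t\beta)$. Multiply all the $s_k$ in the exponential by one parameter, and differentiate with respect to it. We get
\[
\dot C=\kappa(C(t,\cdot),C(\cdot,t')),\qquad\dot f=\kappa(C(t,\cdot),f),\qquad\dot g=\kappa(C(t,\cdot),g).
\]
Since $C$ is divisible by $tt'$, it follows that
\[
\dot\Theta=\kappa(\Theta(t,\cdot),C(\cdot,t'))+\kappa(C(t,\cdot),\Theta(\cdot,t')).
\]
This equation is linear in $\Theta$, so $\Theta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifting}]
There is a finite linear combination $\ell$ of Taylor coefficients in $q,D,s$ such that $\Gamma_v(RP)=\ell(\Xi\,\E'(P))$ for all $P$. Write $a(t)=v\,b(t)+a^\perp(t)$, so that $\eta=b_1$. Under $\E'$ the two parts are independent, and $b$ has mean $f$ and covariance $C/v^2$. A tilde will denote multiplication by $e^{-\eta t}$ in each variable $t$. By Lemma \ref{ranktwo}, the coefficients of $\tl C$ are rational combinations of the products $\tl f_i\tl g_j$.

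Consider the monomials $M$ in the coordinates of $D$ and the coefficients of $\tl f,\tl g,\tl b$ such that $\deg_DM\le\deg_gM$. Put $\Lambda(M)=\ell(\Xi\,\E'(M))$. An invariant $P$ is a polynomial in $\tl b$ and $\tl a^\perp$. Applying Wick's rule to $a^\perp$ writes $\Gamma_v(RP)$ as a sum of constant tensors with coefficients $\Lambda(M)$. So it suffices to prove that all $\Lambda(M)$ vanish. We use lexicographic induction on $(\deg_D,\deg_f,\deg_b)$.

Suppose first that $\deg_fM=0$, and write
\[
M=\prod_{i=1}^d(\delta_i,D)\tl g_{k_i}\cdot\prod_{j=1}^e\tl g_{l_j}\cdot M_b ,
\]
with $M_b$ a monomial in $\tl b$. The orthogonal of $N$ in $H_\C$ has dimension at least $2$, so it contains isotropic vectors $\gamma,\gamma'$ with $(\gamma,\gamma')=1$. The hypothesis applies to
\[
P=\prod_i(\delta_i,\tl a_{k_i})\cdot\prod_j(\gamma,\tl a_{l_j})\cdot(\gamma',a_1)^e\,M_b .
\]
In Wick's rule each factor containing $\gamma$ must be paired with one containing $\gamma'$. The factors containing the $\delta_i$ are replaced by their means or paired with one another. So $e!\,\Lambda(M)$ is a combination of values of $\Lambda$ with smaller $\deg_D$, and it vanishes.

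Suppose now that $M=\tl f_kM'$. Gaussian integration by parts gives
\[
\E'\bigl(\tl f(t)M'\bigr)=\E'\bigl(\tl b(t)M'\bigr)-\frac1{v^2}\sum_{l\ge1}C_l(t)\,\E'\Bigl(\frac\partial{\partial b_l}\bigl(e^{-\eta t}M'\bigr)\Bigr),
\]
where $C_l(t)$ is the coefficient of $t'^l$ in $C$. The first term has smaller $\deg_f$. Differentiating the exponentials in $\eta$ multiplies by $\tl g(t)$ and shifts indices, so these terms also have smaller $\deg_f$. The other terms replace a factor $\tl b$ of $M'$ by $\tl C$. They have the same $\deg_f$ as $M$ and smaller $\deg_b$. No term changes $\deg_D$ or lowers $\deg_g$, so $\Lambda(M)=0$ by induction.
\end{proof}

\section{Conclusion of the proof}\label{conclusion}

Let $X$ be a smooth polarized deformation of $M=M(v)$, and let $n=n_v$. Let $\tau$ be the component of $\tl a_1$ in $T$. By Theorem \ref{formula}, the class $\int_Mh^{2n-2}\tau\otimes\tau$ is a non-zero multiple of $\Omega_T$. So $\tl a_1$ identifies the motive $v^\perp\subset V$ with a summand of $\h(M)(1)$, whose cohomology is $H^2(M)$.

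The motive $V$, its form and the classes $\tl a_k$ are thus given by cycles on powers of $M$, with no further reference to $Y$. Theorem \ref{formula} and the equations \eqref{diagonal} become identities between such cycles.

The moduli stack of polarized deformations of $M$ is smooth and connected. Since the family of the $M(v)$ is locally complete and $Y$ is very general, $X$ is a specialization of $M$. Specialization of Chow groups commutes with intersection products and with pull-back and push-forward along projections. Hence $X$ carries a motive $V$ and classes $\tl a_k$ for which Theorem \ref{formula}, the equations \eqref{diagonal} and Lemma \ref{detect} hold. Again $v^\perp$ is a summand of $\h(X)(1)$ with cohomology $H^2(X)$.

Projecting a divisor of $X$ onto this summand does not change its cohomology class, so it does not change the divisor. Thus every divisor is of the form $(\delta,\tl a_1)$ with $\delta\in CH^0(v^\perp)$. We obtain a non-degenerate subspace
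\[
N_X=\Q v\oplus CH^1(X)\subset CH^0(V).
\]
It has dimension at most $22$, because $h^{1,1}(X)=21$. The formula of Theorem \ref{formula} is an identity for tensors with values in powers of $V$, so it persists after contraction with vectors of $N_X$.

Now let $R$ be a homologically trivial polynomial in the divisors and the Chern classes of $X$. By \eqref{grr} and \eqref{diagonal}, it has the form required in Proposition \ref{lifting} for the subspace $N_X$. For every invariant $P$ the class $\Gamma_v(RP)=\int_XRP$ is homologically trivial. By Proposition \ref{lifting} all these classes are zero, and Lemma \ref{detect} gives $R=0$ in $CH^*(X)$. This proves Theorem \ref{main}.\qed

\end{document}
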